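\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\IG}{I_{GOE}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{assum}{Assumption}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\title{Large deviations for the largest eigenvalue of\\ arbitrary sub-Gaussian Wigner matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the exponential decay rate of the upper tail of the largest eigenvalue of a real Wigner matrix, for every sub-Gaussian law of the entries. If the log-Laplace transform of this law, divided by $t^2$, has limits at $\pm\infty$, we obtain a full large deviation principle with an explicit rate function. This covers all bounded entries. For general sub-Gaussian laws we give a necessary and sufficient condition for the large deviation principle, and we show by an example that the principle can fail.
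\end{abstract}

\section{Introduction}

The spectrum of a Wigner matrix fills the interval $[-2,2]$ \cite{Wig}, and under a fourth moment condition its largest eigenvalue converges to $2$ \cite{FK,BY}. The probability of finding this eigenvalue elsewhere was first estimated for the Gaussian Orthogonal Ensemble (GOE). There, a large deviation principle (LDP) holds at speed $N$ \cite{BDG}, with rate function
\[
\IG(x)=\frac12\int_2^x\sqrt{y^2-4}\,dy,\qquad x\ge2 .
\]
Ma\"ida \cite{Mai} extended this to rank one deformations of the GOE. For tails heavier than Gaussian, deviations come from a few large entries and have a smaller speed \cite{BC,Aug}. Between these two situations lie the sub-Gaussian laws, which are the subject of this article.

Let $\mu$ be a centered probability measure on $\R$ with unit variance, and let $(\xi_{ij})_{i\le j}$ be independent with law $\mu$. We denote by $X_N$ the $N\times N$ symmetric matrix with entries $\xi_{ij}/\sqrt N$ above the diagonal and $\sqrt{2/N}\,\xi_{ii}$ on it, and by $\lambda_H$ the largest eigenvalue of a symmetric matrix $H$. Set
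\[
L(t)=\log\int e^{ty}d\mu(y),\qquad \psi(t)=\frac{L(t)}{t^2},\quad \psi(0)=\frac12,\qquad A=2\sup_{\R}\psi .
\]
The law $\mu$ is sub-Gaussian if $A<\infty$, and sharp sub-Gaussian if $A=1$.

Guionnet and Husson \cite{GH} proved the LDP with rate function $\IG$ in the sharp case, by tilting with spherical integrals. Augeri, Guionnet and Husson \cite{AGH} studied symmetric laws with $A>1$, under technical assumptions which include the existence of a limit of $\psi$ at infinity. They obtained the rate for large $x$, where it is equivalent to $x^2/4A$, and, when $A<2$, on the interval $[2,\sqrt{A-1}+1/\sqrt{A-1}]$, where it equals $\IG$. The strongest result so far is due to Cook, Ducatez and Guionnet \cite{CDG}. Through an $N$-dependent approximation of the rate by restricted spherical integrals, they prove a full LDP under three hypotheses: $L''$ is bounded, $\psi$ satisfies a condition on its limits at $\pm\infty$, and $\sup_\R\psi=\sup_{\R_+}\psi$. The last one excludes, for instance, centered Bernoulli variables of parameter $p>1/2$.

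The natural question is whether sub-Gaussianity alone implies the LDP. We show that it does not, but that it suffices to compute the upper tail, and that the first and third hypotheses of \cite{CDG} can be removed.

\begin{theorem}\label{main}
Let $\mu$ be centered and sub-Gaussian, with unit variance.
\begin{enumerate}
\item[(i)] For every $x>2$,
\[
\frac1N\log\Pp(\lambda_{X_N}\ge x)=-I_N(x)+o(1),
\]
where $I_N$ is defined in \eqref{defIN} in terms of sums of independent real variables. An LDP at speed $N$ holds if and only if $I_N(x)$ converges for every $x>2$.
\item[(ii)] If $\psi$ has a limit at $+\infty$ and a limit at $-\infty$, then $\lambda_{X_N}$ satisfies an LDP on $\R$ at speed $N$, with the good rate function $I_\mu$ given by \eqref{defI}.
\item[(iii)] There is a symmetric sub-Gaussian law, with $L''$ bounded, for which $\lambda_{X_N}$ satisfies no LDP at speed $N$.
\end{enumerate}
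\end{theorem}

We do not tilt by spherical integrals. Once the localized part of the top eigenvector is fixed, we replace the rest of the matrix by a GOE matrix, at a subexponential cost in probability. A Schur complement then reduces the problem to Ma\"ida's theorem.

Several ingredients come from earlier work. The role of vectors with about $\sqrt N$ coordinates of size $N^{-1/4}$ was discovered in \cite{AGH}. Fixing the localized part of the eigenvector, and separating scales by the pigeonhole principle, are ideas of \cite{CDG}. Lindeberg's method is classical for smoothed maxima (see \cite{Cha}), and a multiplicative form of it, of the kind we need, was used by Kim \cite[Section 5]{Kim} for the complexity of spin glasses.

\subsection{Assumptions}

The first assumption is in force throughout the article.

\begin{assum}\label{A1}
The law $\mu$ is centered, has unit variance, and $A<\infty$.
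\end{assum}

The second is used only when it is mentioned.

\begin{assum}\label{A2}
The limits $B_\pm=2\lim_{t\to\pm\infty}\psi(t)$ exist.
\end{assum}

The two limits may differ. By Laplace's method, Assumption \ref{A2} holds as soon as $t^{-2}\log\mu([t,\infty))$ and $t^{-2}\log\mu((-\infty,-t])$ have limits in $[-\infty,0)$ as $t\to+\infty$. We assume neither symmetry nor any concentration property.

\begin{example}
\begin{itemize}
\item (Bounded entries). Here $B_\pm=0$. In particular, for every $p\in(0,1)$, Theorem \ref{main}(ii) applies to the centered adjacency matrix of the Erd\H{o}s--R\'enyi graph $G(N,p)$ divided by $\sqrt{Np(1-p)}$. Indeed, this matrix differs from $X_N$ by a diagonal matrix of norm $O(N^{-1/2})$. For $p>1/2$ one has $\psi\le 1/2$ on $\R_+$ and $A>1$.
\item (Unbounded $L''$). Give the points $\pm k^2$, $k\ge1$, masses proportional to $e^{-k^4}$, and rescale to unit variance. Assumption \ref{A2} holds. However, $L''$ is unbounded, since suitable exponential tilts are shared between two distant atoms.
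\end{itemize}
\end{example}

\subsection{Statement of the results and scheme of the proof}

We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the operator norm. For $x\ge2$, let $g=g(x)=\frac12(x-\sqrt{x^2-4})$, so that $x=g+1/g$ and $1/x\le g\le1$. For $r\in[0,\infty]$, define
\begin{equation}\label{defR}
R(x,r)=\frac12\int_r^{\infty}\Big(x-s-\frac1s\Big)_+ds .
\end{equation}
This function is nondecreasing in $x$ and nonincreasing in $r$, and both partial derivatives are bounded by $x/2$ in absolute value. It equals $\IG(x)$ for $r\le g$ and vanishes for $r\ge1/g$.

Let $\mathcal Z$ be the set of finitely supported real sequences $z$ with $|z|\le1$. Let $\xi_1,\xi_2,\dots$ have law $\mu$ and let $\Gamma$ be standard Gaussian, all independent. For $z\in\mathcal Z$ and $\tau,T\ge0$, put
\[
Y_z=\sum_iz_i\xi_i+\sqrt{1-|z|^2}\,\Gamma,\qquad
\Lambda_z(\tau)=\log\E e^{\tau Y_z^2},\qquad
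\Lambda_{z,T}(\tau)=\log\E e^{\tau Y_z^2\one_{|Y_z|\le T}} .
\]
A star denotes the one-sided Legendre transform $\Lambda^*(s)=\sup_{\tau\ge0}\{\tau s-\Lambda(\tau)\}$, which is nonnegative and nondecreasing on $\R$. For a unit vector $u\in\R^N$, let
\[
D_{N,u}(a)=-\frac1N\log\Pp\big(\langle u,X_Nu\rangle\ge a\big)
\]
and
\begin{equation}\label{defINu}
I_N(x;u,T)=\inf_{a\in\R,\ r\ge0}\Big\{D_{N,u}(a)+\Lambda_{u,T}^*\big(r(x-a)\big)+R(x,r)\Big\}.
\end{equation}
Finally, let $\mathcal U_N$ be the set of unit vectors with at most $N/\log N$ nonzero coordinates, and
\begin{equation}\label{defIN}
I_N(x)=\inf_{u\in\mathcal U_N}I_N(x;u,N^{1/20}).
\end{equation}

\begin{theorem}\label{general}
Under Assumption \ref{A1}, for every $x>2$,
\begin{equation}\label{tail}
\lim_{N\to\infty}\Big(\frac1N\log\Pp(\lambda_{X_N}\ge x)+I_N(x)\Big)=0 .
\end{equation}
Moreover, $\lambda_{X_N}$ satisfies an LDP at speed $N$ if and only if $I_N(x)$ converges for every $x>2$. In that case the rate function is good, infinite on $(-\infty,2)$, and equal to $\lim I_N$ on $[2,\infty)$, where it is continuous and strictly increasing.
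\end{theorem}

The three terms of \eqref{defINu} correspond to three independent blocks of $X_N$. Think of $u$ as the normalized localized part of the top eigenvector, with support $S$. The block $S\times S$ produces $a=\langle u,X_Nu\rangle$. The block $S^c\times S$ produces the restriction $h$ of $X_Nu$ to $S^c$, whose coordinates are independent copies of $Y_u/\sqrt N$. The block $W$ indexed by $S^c\times S^c$ must then give $W+hh^T/(x-a)$ an eigenvalue above $x$. We will see that this costs $R(x,r)$, with $r=|h|^2/(x-a)$.

Small deviations are universal for every sub-Gaussian law.

\begin{proposition}\label{bulk}
There is $x_A>2$, depending only on $A$, such that $I_N=\IG$ on $[2,x_A]$ for all $N$. If $1<A<2$, one can take $x_A=\sqrt{A-1}+1/\sqrt{A-1}$. If $A=1$, then $I_N=\IG$ on $[2,\infty)$.
\end{proposition}

To describe the limit of $I_N$ under Assumption \ref{A2}, extend $\psi$ by $\psi(\pm\infty)=B_\pm/2$. For $z\in\mathcal Z$, let $p_\pm=\sum_{i:\pm z_i>0}z_i^2$ and
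\begin{equation}\label{defAz}
A(z)=2\sup_{\pi}\iint\psi(st)\,d\rho(s)\,d\rho(t),\qquad \rho=p_+\delta_{+\infty}+p_-\delta_{-\infty}+\pi,
\end{equation}
where $\pi$ ranges over the finitely supported positive measures on $\R\setminus\{0\}$ of mass $1-|z|^2$. Note that $0\le A(z)\le A$. The constant $A_*=A(0)$ belongs to $[1,A]$ and is defined without Assumption \ref{A2}. We set $I_\mu=+\infty$ on $(-\infty,2)$ and, for $x\ge2$,
\begin{equation}\label{defI}
I_\mu(x)=\inf_{z\in\mathcal Z,\ r>0}\Big\{R(x,r)+\sup_{\theta\ge0}\big[\theta x-A(z)\theta^2-\Lambda_z(\theta/r)\big]\Big\}.
\end{equation}

\begin{theorem}\label{ldp}
Under Assumptions \ref{A1} and \ref{A2}, $\lambda_{X_N}$ satisfies an LDP at speed $N$ with good rate function $I_\mu$. We have $I_\mu\le\IG$, with equality on $[2,x_A]$, and
\begin{equation}\label{growth}
I_\mu(x)=\frac{x^2}{4A_*}+O(\log x)\qquad\text{as }x\to+\infty .
\end{equation}
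\end{theorem}

\begin{remark}\label{simple}
If $\sup_{\R_+}\psi=A/2$, taking for $\pi$ a Dirac mass shows that $A_*=A$. Otherwise $A_*<A$, because $\{st<0\}$ has $\pi\otimes\pi$-measure at most $1/2$. Thus the growth $x^2/4A$ found in \cite{AGH} does not extend to all asymmetric laws. If $B_+=B_-=B$, then
\begin{equation}\label{AzB}
A(z)=B+(A_*-B)(1-|z|^2)^2 .
\end{equation}
If $\mu$ is symmetric and $\psi$ is nondecreasing on $\R_+$, then $A(z)=A$ and $\Lambda_z\le\Lambda_{e_1}$, where $e_1=(1,0,\dots)$. The infimum in \eqref{defI} can then be restricted to $z=e_1$.
\end{remark}

The next statement was obtained in \cite{CDG} under the hypotheses recalled above.

\begin{proposition}\label{univ}
Under Assumption \ref{A1} alone, $\lambda_{X_N}$ satisfies the LDP with rate function $\IG$ if and only if $A=1$.
\end{proposition}

Assumption \ref{A2} is therefore not necessary for the LDP, but it cannot be dropped.

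\begin{theorem}\label{fail}
There is a symmetric law satisfying Assumption \ref{A1}, with $L''$ bounded, such that
\[
\lim_{x\to+\infty}\Big(\limsup_{N\to\infty}\frac1N\log\Pp(\lambda_{X_N}\ge x)-\liminf_{N\to\infty}\frac1N\log\Pp(\lambda_{X_N}\ge x)\Big)=+\infty .
\]
For this law, $\lambda_{X_N}$ satisfies no LDP at speed $N$.
\end{theorem}

Theorem \ref{main} is contained in Theorems \ref{general}, \ref{ldp} and \ref{fail}. We close this section with some elementary estimates. For a unit vector $v$ and $\theta\in\R$,
\begin{equation}\label{laplace}
\frac1N\log\E e^{\theta N\langle v,X_Nv\rangle}
=2\theta^2\Big(\sum_{i\ne j}v_i^2v_j^2\,\psi(2\theta\sqrt Nv_iv_j)+\sum_iv_i^4\,\psi(\sqrt{2N}\theta v_i^2)\Big)\le A\theta^2 .
\end{equation}
Chernoff's inequality and a $1/4$-net of the sphere give
\begin{equation}\label{norm}
\Pp(|\langle v,X_Nv\rangle|\ge t)\le2e^{-Nt^2/4A},\qquad \Pp(\|X_N\|\ge K)\le2\cdot9^Ne^{-NK^2/16A}.
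\end{equation}
Next, $\E e^{tY_z}\le e^{\sigma_z^2t^2/2}$ with $\sigma_z^2=1+(A-1)|z|^2\le A$. Jensen's inequality and the identity $e^{\tau y^2}=\E e^{\sqrt{2\tau}\Gamma y}$ yield
\begin{equation}\label{Lam}
\tau\le\Lambda_z(\tau)\le-\tfrac12\log(1-2\sigma_z^2\tau),
\end{equation}
the upper bound being valid when $2\sigma_z^2\tau<1$. Hence there is $T_0=T_0(A)$ such that $\E[Y_z^2\one_{|Y_z|\le T}]\ge1/2$ for all $z$ and all $T\ge T_0$. For such $T$, $\Lambda_{z,T}^*$ vanishes on $(-\infty,1/2]$.

\begin{lemma}\label{lip}
The infimum in \eqref{defINu} can be restricted to $r\le1/g(x)$, and $0\le I_N(x;u,T)\le\IG(x)$. If $T\ge T_0$ and $2\le x\le y$, then
\[
0\le I_N(y;u,T)-I_N(x;u,T)\le2y^3(y-x).
\]
The same bounds hold for $I_N$ when $N$ is large.
\end{lemma}

\begin{proof}
Lowering $r$ to $1/g(x)$ increases none of the three terms. The choice $r=0$, $a\to-\infty$ gives the bound $\IG(x)$, and monotonicity in $x$ is clear. Now let $\eps=y-x$, $a\in\R$ and $r\le x$. Put $s=\max(r(x-a),1/2)$ and $r'=r/(1+2\eps r)$. Then
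\[
r'(y-a)\le\frac{s+\eps r}{1+2\eps r}\le s,
\]
so $\Lambda_{u,T}^*(r'(y-a))\le\Lambda^*_{u,T}(s)=\Lambda^*_{u,T}(r(x-a))$. Since $r-r'\le2\eps x^2$, we also have $R(y,r')\le R(x,r)+2y^3\eps$.
\end{proof}

\subsection*{Organization of the paper}
Section \ref{sec:comp} contains the comparison with the GOE, from which we derive \eqref{tail} in Section \ref{sec:bounds}. In Section \ref{sec:bulk} we prove Proposition \ref{bulk} and complete the proof of Theorem \ref{general}. The limit of $I_N$ is computed in Section \ref{sec:limit}, which gives Theorem \ref{ldp} and Proposition \ref{univ}. Theorem \ref{fail} is proved in Section \ref{sec:osc}. The appendix deals with the lower tail.

\section{Comparison with the GOE on delocalized vectors}\label{sec:comp}

In this section $W$ is an $n\times n$ principal submatrix of $X_N$, with $N-2N/\log N\le n\le N$, and $W^\gamma$ is the same matrix built from standard Gaussian variables. All estimates are uniform in $n$. Let
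\[
\mathcal D=\{v\in\R^n:\ |v|\le1,\ \|v\|_\infty\le N^{-3/7}\}.
\]

\begin{lemma}\label{lindeberg}
Let $\eps,M>0$. There are $C$ and $N_0$, depending only on $\eps,M,A$, with the following property. For $N\ge N_0$, $y\in\R$ and any bounded function $c:\mathcal D\to\R$, the function $F(H)=\sup_{v\in\mathcal D}\{c(v)+\langle v,Hv\rangle\}$ satisfies
\[
\Pp(F(W)\ge y)\le e^{CN^{13/14}}\Big(\Pp(F(W^\gamma)\ge y-\eps)+e^{-MN}\Big).
\]
The same holds with $W$ and $W^\gamma$ exchanged.
\end{lemma}

\begin{proof}
By \eqref{norm}, there is $K$ such that $\|W\|$ and $\|W^\gamma\|$ exceed $K$ with probability at most $e^{-MN}/2$. Take $\eta\in(0,1)$ with $\eta(1+4K)\le\eps/3$, and $\beta$ with $\beta^{-1}\log(3/\eta)\le\eps/3$. Split $\mathcal D$ into at most $(3/\eta)^N$ pieces of diameter at most $2\eta$. In each piece choose a point where $c$ is within $\eta$ of its supremum on that piece, and call $\mathcal D_0$ the set of these points. Define
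\[
F_\beta(H)=\frac1{\beta N}\log\sum_{v\in\mathcal D_0}e^{\beta N(c(v)+\langle v,Hv\rangle)} .
\]
Then $F_\beta\le F+\eps/3$ everywhere, and $F_\beta(H)\ge F(H)-\eps/3$ if $\|H\|\le K$. Fix a smooth function $\phi:\R\to[-M-1,0]$ equal to $0$ on $[-\eps/3,\infty)$ and to $-M-1$ on $(-\infty,-2\eps/3]$. With $G=N\phi(F_\beta-y)$, we have
\begin{equation}\label{sandwich}
\Pp(F(W)\ge y)\le\E e^{G(W)}+\tfrac12e^{-MN},\qquad
\E e^{G(W^\gamma)}\le\Pp(F(W^\gamma)\ge y-\eps)+e^{-(M+1)N}.
\end{equation}

Freeze all the variables except $t=\xi_{ij}$. The coefficient of $t$ in $N\langle v,Wv\rangle$ is bounded by $\delta=2N^{-5/14}$, uniformly in $v\in\mathcal D$. The $k$-th derivative of $NF_\beta$ in $t$ is $\beta^{k-1}$ times the $k$-th cumulant of this coefficient under a probability measure on $\mathcal D_0$. Therefore $|\partial_t^kG|\le C\delta^k$ for $k=1,2,3$, with $C$ independent of $c$ and $y$. The function $f(t)=e^{G}$ thus satisfies
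\[
|f''(0)|\le C\delta^2f(0),\qquad |f'''(t)|\le C\delta^3e^{C\delta|t|}f(0).
\]
Whether $t$ has law $\mu$ or is standard Gaussian, Taylor's formula gives
\[
\E f(t)=f(0)+\tfrac12f''(0)+O(\delta^3)f(0).
\]
For large $N$, the ratio of these two expectations is thus $1+O(\delta^3)$, uniformly in the frozen variables. Replacing the entries one at a time, we obtain
\[
\big|\log\E e^{G(W)}-\log\E e^{G(W^\gamma)}\big|=O(N^2\delta^3)=O(N^{13/14}).
\]
Together with \eqref{sandwich}, this proves the claim. The argument is symmetric in $W$ and $W^\gamma$.
\end{proof}

We will use Ma\"ida's theorem, which reads as follows in our normalization. The case $r=0$ is the result of \cite{BDG}.

\begin{theorem}[\cite{Mai}]\label{maida}
Let $X_N^\gamma$ be a GOE matrix, $e$ a unit vector and $r\ge0$. The largest eigenvalue of $X^\gamma_N+ree^T$ satisfies an LDP at speed $N$. The rate function is infinite on $(-\infty,2)$ and continuous on $[2,\infty)$. It vanishes at $2$ if $r\le1$ and at $r+1/r$ if $r>1$, and its derivative at $y>2$ is $\frac12\big(1/g(y)-\max(r,g(y))\big)$.
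\end{theorem}

Since $R(2,r)=0$ and $\partial_xR(x,r)=\frac12(1/g-\max(r,g))_+$, the infimum of this rate function on $[x,\infty)$ is $R(x,r)$. It follows that for $x>2$,
\begin{equation}\label{deformed}
\frac1N\log\Pp(\lambda_{W^\gamma+ree^T}\ge x)=-R(x,r)+o(1),
\end{equation}
uniformly in $r\ge0$ and $e$. Indeed, $W^\gamma$ has the law of $\sqrt{n/N}X_n^\gamma$, the probability does not depend on $e$ and is monotone in $x$ and $r$, and $R$ is continuous and vanishes for large $r$.

For $a\in\R$ and $h\in\R^n$, define
\[
F_{a,h}(H)=\sup\big\{\alpha^2a+2\alpha\langle h,v\rangle+\langle v,Hv\rangle:\ v\in\mathcal D,\ \alpha^2+|v|^2\le1\big\}.
\]
We agree that $|h|^2/(x-a)_+=\infty$ whenever $a\ge x$.

\begin{proposition}\label{border}
Fix $x>2$ and $\eps>0$. Uniformly in $a$ and $h$,
\begin{equation}\label{borderup}
\frac1N\log\Pp\big(F_{a,h}(W)\ge x+\eps\big)\le-R\Big(x,\frac{|h|^2}{(x-a)_+}\Big)+o(1).
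\end{equation}
Uniformly in $a$ and in $h$ such that $|h|\ge1/2$ and $\|h\|_\infty\le N^{-9/20}$,
\begin{equation}\label{borderlow}
\frac1N\log\Pp\big(F_{a,h}(W)\ge x-\eps\big)\ge-R\Big(x,\frac{|h|^2}{(x-a)_+}\Big)-o(1).
\end{equation}
\end{proposition}

\begin{proof}
Let $H=\begin{pmatrix}a&h^T\\h&W^\gamma\end{pmatrix}$. If $a\ge x$, then $\lambda_H\ge x$. If $a<x$, then $x-H$ is positive definite if and only if its Schur complement $x-W^\gamma-hh^T/(x-a)$ is. So by \eqref{deformed},
\begin{equation}\label{schur}
\frac1N\log\Pp(\lambda_H\ge x)=-R\Big(x,\frac{|h|^2}{(x-a)_+}\Big)+o(1)
\end{equation}
uniformly in $a$ and $h$. Maximizing first over $\alpha$ shows that $F_{a,h}$ has the form required in Lemma \ref{lindeberg}. We apply that lemma with $M=\IG(x)+1$, so that $e^{-MN}$ is negligible compared with $\Pp(\lambda_H\ge x)$. Since $F_{a,h}(W^\gamma)\le\max(\lambda_H,0)$, we get \eqref{borderup}.

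For \eqref{borderlow}, it is enough to show that $\Pp(F_{a,h}(W^\gamma)\ge x)\ge\frac12\Pp(\lambda_H\ge x)$. Let $(\alpha,v)$ be a unit top eigenvector of $H$. Let $O$ be Haar distributed on the orthogonal matrices fixing $h$, and independent of $W^\gamma$. The component of $Ov$ along $h$ has coordinates at most $2N^{-9/20}$ in absolute value. Given $W^\gamma$, its component in $h^\perp$ is uniform on a sphere of radius at most $1$. Each coordinate of this component therefore exceeds $N^{-9/20}$ in absolute value with probability at most $2e^{-cN^{1/10}}$. Hence, for large $N$, $Ov\in\mathcal D$ with conditional probability at least $1/2$. In that case the test vector $(\alpha,Ov)$ gives $F_{a,h}(OW^\gamma O^T)\ge\lambda_H$. As $OW^\gamma O^T$ has the law of $W^\gamma$, the proof is complete.
\end{proof}

\section{General bounds on the upper tail}\label{sec:bounds}

For a deterministic unit vector $u$ with support $S$, we write
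\[
a=\langle u,X_Nu\rangle,\qquad Y_j=\sqrt N\,(X_Nu)_j\quad(j\notin S).
\]
The $Y_j$ are independent copies of $Y_u$. The variable $a$, the family $(Y_j)$ and the block of $X_N$ indexed by $S^c\times S^c$ are independent.

\subsection{Proof of the lower bound}

\begin{proposition}\label{lower}
For every $x>2$, $\ \frac1N\log\Pp(\lambda_{X_N}\ge x)\ge-I_N(x)-o(1)$.
\end{proposition}

\begin{proof}
Let $\eps\in(0,1/2)$, $y=x+\eps$ and $T=N^{1/20}$. Choose $u\in\mathcal U_N$, $a_0\in\R$ and $r\le y$, depending on $N$, which achieve the infimum $I_N(y)$ up to $\eps$. Put $s=\max(r(y-a_0),1/2)$. Then
\begin{equation}\label{choice}
D_{N,u}(a_0)+\Lambda^*_{u,T}(s)+R(y,r)\le I_N(y)+\eps\le\IG(y)+\eps .
\end{equation}

Let $\zeta_j=Y_j^2\one_{|Y_j|\le T}$. As $\Lambda^*_{u,T}(s)<\infty$, there is a law $\nu$ on $[0,T^2]$ with mean at least $s$ whose relative entropy with respect to the law of $\zeta_j$ is $\Lambda^*_{u,T}(s)$. It is an exponential tilt of that law, or the Dirac mass at the top of its support. If the $\zeta_j$ are independent with law $\nu$, then $\frac1N\sum_{j\notin S}\zeta_j$ has mean at least $(1-1/\log N)s$ and variance at most $T^4/N\to0$. It therefore exceeds $(1-\eps)s$ with probability tending to $1$. The entropy inequality $Q(E)\log(1/P(E))\le H(Q|P)+\log2$ then gives
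\[
\Pp\Big(\frac1N\sum_{j\notin S}\zeta_j\ge(1-\eps)s\Big)\ge e^{-N\Lambda^*_{u,T}(s)-o(N)} .
\]
The probability that more than $N/\log N$ of the $|Y_j|$ exceed $T$ is at most $2^N(2e^{-T^2/2A})^{N/\log N}$, which is superexponentially small. Set $J=\{j\notin S:|Y_j|\le T\}$ and $h=(Y_j/\sqrt N)_{j\in J}$. We have shown that the event
\[
\mathcal E=\big\{a\ge a_0,\ \ |h|^2\ge(1-\eps)s,\ \ \#J\ge N-2N/\log N\big\}
\]
has probability at least $\exp(-ND_{N,u}(a_0)-N\Lambda^*_{u,T}(s)-o(N))$.

Condition on $a$ and $(Y_j)$, and let $W$ be the block of $X_N$ indexed by $J\times J$. The test vectors $\alpha u+v$, with $v$ supported in $J$, show that $F_{a,h}(W)\ge x$ implies $\lambda_{X_N}\ge x$. On $\mathcal E$ we have $|h|\ge1/2$, $\|h\|_\infty\le N^{-9/20}$ and $|h|^2/(y-a)_+\ge(1-\eps)r$. Applying \eqref{borderlow} at the point $y$, and then \eqref{choice}, we get
\[
\frac1N\log\Pp(\lambda_{X_N}\ge x)\ge-D_{N,u}(a_0)-\Lambda^*_{u,T}(s)-R(y,(1-\eps)r)-o(1)\ge-I_N(y)-(1+y^2)\eps-o(1).
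\]
We conclude with Lemma \ref{lip}, letting $\eps\to0$.
\end{proof}

\subsection{Proof of the upper bound}

We prove the upper bound with a smaller set of vectors, as this will be useful in Section \ref{sec:limit}. Let $\mathcal S_N$ be the set of pairs $(u,T)$ such that $\log N\le T\le N^{1/40}$ and $u$ is a unit vector each of whose nonzero coordinates is either
\[
\text{\emph{large}: }\ |u_i|\ge T^{-1},\qquad\text{or \emph{medium}: }\ T^8N^{-1/2}\le|u_i|\le T^{-7}.
\]
Such a vector has at most $N/T^{16}$ nonzero coordinates.

\begin{proposition}\label{upper}
For every $x>2$,
\[
\frac1N\log\Pp(\lambda_{X_N}\ge x)\le-\inf_{(u,T)\in\mathcal S_N}I_N(x;u,T^2)+o(1).
\]
\end{proposition}

If $(u,T)\in\mathcal S_N$, then $u\in\mathcal U_N$ and $T^2\le N^{1/20}$. Since $I_N(x;u,\cdot)$ is nonincreasing, we have $I_N(x;u,T^2)\ge I_N(x)$. Propositions \ref{lower} and \ref{upper} therefore prove \eqref{tail}, and also
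\begin{equation}\label{separated}
I_N(x)=\inf_{(u,T)\in\mathcal S_N}I_N(x;u,T^2)+o(1).
\end{equation}

\begin{proof}
Let $M=\IG(x)+1$, and take $K$ such that $\Pp(\|X_N\|>K)\le e^{-MN}$. Fix $\eps>0$ with $y=x-3\eps>2$, and an integer $m$ with $2Km^{-1/2}<\eps$. Put $T_k=(\log N)^{8^k}$. For each $k\le m$ and each set $S$ of indices, choose a $1/N$-net of the set of vectors $u$ with support $S$ such that $(u,T_k)\in\mathcal S_N$, made of points of this set. Let $\mathcal S_N'$ be the resulting family of pairs $(u,T_k)$. Its cardinality is $\exp(O(N\log N/T_1^{16}))=e^{o(N)}$.

Suppose that $\lambda_{X_N}\ge x$ and $\|X_N\|\le K$, and let $v$ be a unit top eigenvector. For large $N$, the $m$ sets
\[
\big\{i:\ T_kN^{-1/2}<|v_i|<T_{k+1}N^{-1/2}\ \text{ or }\ T_{k+1}^{-1}<|v_i|<T_k^{-1}\big\},\qquad1\le k\le m,
\]
are disjoint. One of them thus carries at most $1/m$ of $\sum v_i^2$. Let $T$ be the corresponding $T_k$, and set the coordinates in this set to zero. What remains of $v$ can be written $w+v'$, where the supports are disjoint, $\|v'\|_\infty\le TN^{-1/2}$, and the nonzero $|w_i|$ lie in $[T^8N^{-1/2},T^{-8}]\cup[T^{-1},1]$.

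If $|w|\ge1/T$, then $(w/|w|,T)\in\mathcal S_N$. We then set $\alpha=|w|$, and let $u$ be a point of the net with the same support as $w$ and within $1/N$ of $w/|w|$. If $|w|<1/T$, we set $\alpha=0$ and $u=e_1$, and we replace $v'_1$ by $0$. In both cases $(u,T)\in\mathcal S'_N$, the vector $v'$ vanishes on the support $S$ of $u$, $\alpha^2+|v'|^2\le1$, and $|v-\alpha u-v'|\le m^{-1/2}+o(1)$. Hence, for large $N$,
\[
\alpha^2a+2\alpha\langle X_Nu,v'\rangle+\langle v',X_Nv'\rangle\ge x-\eps .
\]
Let $h=(Y_j\one_{|Y_j|\le T^2}/\sqrt N)_{j\notin S}$, and let $W$ be the block of $X_N$ indexed by $S^c\times S^c$. Then
\[
|\langle X_Nu,v'\rangle-\langle h,v'\rangle|\le\frac TN\sum_{j\notin S}|Y_j|\one_{|Y_j|>T^2}\le\frac1{TN}\sum_{j\notin S}Y_j^2\le\frac{K^2}T=o(1).
\]
As $v'\in\mathcal D$, we deduce that $F_{a,h}(W)\ge x-2\eps=y+\eps$. A union bound over $\mathcal S'_N$ and \eqref{borderup}, applied conditionally on $(a,h)$, now give
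\begin{equation}\label{union}
\Pp(\lambda_{X_N}\ge x)\le e^{-MN}+e^{o(N)}\max_{(u,T)\in\mathcal S'_N}\E\exp\Big(-NR\Big(y,\frac{|h|^2}{(y-a)_+}\Big)\Big).
\end{equation}

Fix $(u,T)$, and consider the independent random variables $Z_1=D_{N,u}(a)$ and $Z_2=\Lambda^*_{u,T^2}(|h|^2)$. In \eqref{defINu}, take $r=|h|^2/(y-a)$ if $a<y$, and $r=y$ otherwise. Since $I_N(y;u,T^2)\le M$, we obtain
\[
\min(Z_1,M)+\min(Z_2,M)+R\Big(y,\frac{|h|^2}{(y-a)_+}\Big)\ge I_N(y;u,T^2).
\]
For any real random variable $U$, the function $\bar F(t)=\Pp(U\ge t)$ satisfies $\Pp(\bar F(U)\le p)\le p$. Moreover $\Pp(|h|^2\ge s)\le e^{-N\Lambda^*_{u,T^2}(s)}$ by Chernoff's inequality. Therefore $\Pp(Z_i\ge t)\le e^{-Nt}$ for $i=1,2$, and so $\E e^{N\min(Z_i,M)}\le1+NM$. The expectation in \eqref{union} is thus at most $(1+NM)^2e^{-NI_N(y;u,T^2)}$. We conclude with Lemma \ref{lip}, letting $\eps\to0$.
\end{proof}

\section{Deviations near the bulk and the criterion for the LDP}\label{sec:bulk}

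For $r>0$, $\theta\ge0$ and $a\in\R$, Chernoff's inequality and the definition of $\Lambda^*_{u,T}$ give
\begin{equation}\label{chernoff}
D_{N,u}(a)+\Lambda^*_{u,T}(r(x-a))\ge\theta x-\frac1N\log\E e^{\theta N\langle u,X_Nu\rangle}-\Lambda_{u,T}(\theta/r).
\end{equation}

\begin{proof}[Proof of Proposition \ref{bulk}]
We know that $I_N\le\IG$, and that $R(x,r)=\IG(x)$ for $r\le g$. By \eqref{laplace} and \eqref{chernoff}, it is enough to find, for every unit vector $u$ and every $r\in(g,1/g]$, some $\theta\ge0$ such that
\begin{equation}\label{goal}
\theta x-A\theta^2-\Lambda_u(\theta/r)\ge\IG(x)-R(x,r)=\frac{(r-g)(2x-r-g)}4-\frac12\log\frac rg .
\end{equation}

Suppose first that $A<2$, and take $\theta=(r-g)/2A$. By \eqref{Lam}, the left-hand side of \eqref{goal} is at least
\[
\frac{(r-g)(2x-r+g)}{4A}-\frac12\log\frac rg .
\]
So \eqref{goal} holds if $2g\ge(A-1)(2x-r-g)$. Since $2x-r-g\le2/g$, it suffices that $g^2\ge A-1$. This is always true if $A=1$, and otherwise it means that $x\le\sqrt{A-1}+1/\sqrt{A-1}$.

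Now let $A$ be arbitrary. For $\tau\le1/4A$, expanding the exponential and using \eqref{Lam},
\[
\Lambda_u(\tau)\le\E e^{\tau Y_u^2}-1\le\tau+(4A\tau)^2\,\E e^{Y_u^2/4A}\le\tau+16\sqrt2A^2\tau^2 .
\]
If $x$ is close enough to $2$, then $r>g\ge3/4$. For small $\theta$, the left-hand side of \eqref{goal} is then at least $\frac23\theta-C\theta^2$, with $C$ depending only on $A$. For a suitable $\theta$ it is therefore at least some $c(A)>0$. It remains to choose $x_A$ so close to $2$ that $\IG(x_A)\le c(A)$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{general}]
Suppose that an LDP holds with some rate function $\mathcal I$. By \eqref{tail}, for $x>2$ and $\eps>0$,
\[
\limsup_NI_N(x)\le\inf_{(x,\infty)}\mathcal I\le\inf_{[x+\eps,\infty)}\mathcal I\le\liminf_NI_N(x+\eps).
\]
Lemma \ref{lip} then shows that $I_N(x)$ converges.

Conversely, suppose that $I_N\to I$ pointwise. By Lemma \ref{lip} and Proposition \ref{bulk}, $I$ is continuous on $[2,\infty)$, vanishes at $2$ and is positive on $(2,\infty)$. Let $2<y<x$ and $n=\lceil Ny^2/x^2\rceil$. An $n\times n$ principal submatrix of $X_N$ has the law of $\sqrt{n/N}X_n$, so $\Pp(\lambda_{X_N}\ge y)\ge\Pp(\lambda_{X_n}\ge x)$. Taking limits,
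\[
I(y)\le\frac{y^2}{x^2}I(x).
\]
Thus $I$ is strictly increasing and tends to infinity. For $x>2$ and $\delta>0$, it follows that
\[
\Pp(x\le\lambda_{X_N}<x+\delta)=\Pp(\lambda_{X_N}\ge x)-\Pp(\lambda_{X_N}\ge x+\delta)=e^{-NI(x)+o(N)} .
\]
By Lemma \ref{lowertail} in the appendix, $\Pp(\lambda_{X_N}\le2-\delta)$ is superexponentially small, so that also $\Pp(|\lambda_{X_N}-2|<\delta)\to1$. This gives the lower bound for open sets. For the upper bound, only closed sets which do not contain $2$ need to be considered. Such a set is contained in $(-\infty,2-\delta]\cup[x,\infty)$ for some $\delta>0$, where $x$ is its smallest point above $2$, if there is one. We conclude with \eqref{tail} and Lemma \ref{lowertail}.
\end{proof}

\section{Case where $\psi$ has limits at infinity}\label{sec:limit}

In view of Section \ref{sec:osc}, we work along subsequences. Let $\mathcal N$ be an infinite set of integers and let $B_\pm\ge0$ be such that
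\begin{equation}\label{flat}
\lim_{N\to\infty,\ N\in\mathcal N}\ \sup_{\log N\le t\le N}\big|\psi(\pm t)-B_\pm/2\big|=0 .
\end{equation}
Define $A(z)$ by \eqref{defAz} with these values of $B_\pm$, and let $I(x)$ be the right-hand side of \eqref{defI}. Under Assumption \ref{A2}, all integers are allowed and $I=I_\mu$.

\begin{proposition}\label{limit}
Under \eqref{flat}, $I_N(x)\to I(x)$ along $\mathcal N$, for every $x\ge2$.
\end{proposition}

For $r\le1/x$, the supremum in \eqref{defI} is zero by \eqref{Lam}. Hence $0\le I\le\IG$, and we may assume that $x>2$. The convex functions $\theta\mapsto A(z)\theta^2$ and $\theta\mapsto\Lambda_z(\theta/r)$ on $\R_+$ are both finite near $0$. The Legendre transform of their sum is therefore the infimal convolution of their transforms \cite[Theorem 16.4]{Roc}. This gives
\begin{equation}\label{primal}
I(x)=\inf_{z\in\mathcal Z,\ r>0,\ a\ge0}\Big\{\frac{a^2}{4A(z)}+\Lambda_z^*(r(x-a))+R(x,r)\Big\},
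\end{equation}
where, if $A(z)=0$, the first term is $0$ for $a=0$ and $+\infty$ for $a>0$. In the next two subsections, limits are taken along $\mathcal N$.

\subsection{Proof of the lower bound on $I_N$}

\begin{lemma}\label{domination}
Fix $\Theta<\infty$. For $(u,T)\in\mathcal S_N$, let $z$ be the vector of the large coordinates of $u$. Uniformly in $(u,T)$ and in $\theta,\tau\in[0,\Theta]$,
\[
\frac1N\log\E e^{\theta N\langle u,X_Nu\rangle}\le A(z)\theta^2+o(1),\qquad \Lambda_{u,T^2}(\tau)\le\Lambda_z(\tau)+o(1).
\]
\end{lemma}

\begin{proof}
For $\theta\le1/\log N$, the first bound follows from \eqref{laplace}. Let $\theta>1/\log N$, and consider a nonzero term of \eqref{laplace} which involves a large coordinate. The argument of $\psi$ in this term has absolute value between $\theta T^7\ge\log N$ and $2\Theta\sqrt N\le N$. So $\psi$ can be replaced there by $B_\pm/2$, according to the sign of its argument, with a uniform error $o(1)$. The medium coordinates satisfy $\sum u_i^4\le T^{-14}$, so their diagonal terms can be replaced by $u_i^4\psi(2\theta\sqrt Nu_i^2)$. The bracket in \eqref{laplace} thus equals $\iint\psi(st)\,d\rho\,d\rho+o(1)$, where $\rho$ is as in \eqref{defAz} with
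\[
\pi=\sum_{i\text{ medium}}u_i^2\,\delta_{\sqrt{2\theta}N^{1/4}u_i}.
\]
This proves the first bound.

For the second, let $b=\sqrt{2\tau}$ and $C=\sqrt{2\Theta}+1$. If $|y|\le T^2$, then
\begin{equation}\label{HS}
\E\big[e^{b\Gamma y}\one_{|\Gamma|\le CT^2}\big]=e^{\tau y^2}\,\Pp(|\Gamma+by|\le CT^2)\ge(1-o(1))\,e^{\tau y^2}.
\end{equation}
Since $L(t)=t^2/2+O(|t|^3)$ near $0$, we have for $|t|\le C^2T^2$
\[
\log\E e^{tY_u}-\log\E e^{tY_z}=\sum_{i\text{ medium}}\Big(L(tu_i)-\frac{t^2u_i^2}2\Big)=O(|t|^3T^{-7})=O(1/T).
\]
Integrate \eqref{HS} against the law of $Y_u$, and use this estimate with $t=b\Gamma$. We find
\[
\E\big[e^{\tau Y_u^2}\one_{|Y_u|\le T^2}\big]\le(1+o(1))\,\E e^{\tau Y_z^2}.
\]
It remains to note that $\Pp(|Y_u|>T^2)=o(1)$ and $\E e^{\tau Y_z^2}\ge1$.
\end{proof}

Fix $\eps>0$ and put $y=x+\eps$. Let $(u,T)\in\mathcal S_N$, $a\in\R$ and $r\le y$. We claim that, uniformly in these parameters,
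\begin{equation}\label{claim}
D_{N,u}(a)+\Lambda^*_{u,T^2}(r(y-a))+R(y,r)\ge I(x)-o(1).
\end{equation}
If $r\le g(y)$, this holds because $R(y,r)=\IG(y)\ge I(x)$. Otherwise, let $\theta_0=\IG(x)/\eps$ and
\[
\varphi(\theta)=\theta x-A(z)\theta^2-\Lambda_z(\theta/r).
\]
By \eqref{chernoff} and Lemma \ref{domination}, the left-hand side of \eqref{claim} is at least
\[
R(x,r)+\sup_{0\le\theta\le\theta_0}\{\varphi(\theta)+\eps\theta\}-o(1).
\]
If $\varphi(\theta_0)\ge0$, this supremum is at least $\IG(x)\ge I(x)$. If $\varphi(\theta_0)<0$, then $\varphi<0$ on $[\theta_0,\infty)$, because $\varphi$ is concave and $\varphi(0)=0$. The supremum is then at least $\sup_{\theta\ge0}\varphi$. In both cases \eqref{claim} follows.

By \eqref{separated}, we get $\liminf I_N(x+\eps)\ge I(x)$. Lemma \ref{lip} then gives $\liminf I_N(x)\ge I(x)$.

\subsection{Proof of the upper bound on $I_N$}

Fix $z$, $r$ and $a$ for which the bracket in \eqref{primal} is finite, and a small $\eps>0$. We construct vectors $u=u^N\in\mathcal U_N$ such that
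\begin{gather}
\limsup D_{N,u}(a-\eps)\le\frac{a^2}{4A(z)}+O(\eps),\label{cost1}\\
\limsup\Lambda^*_{u,N^{1/20}}(r(x-a)-r\eps)\le\Lambda_z^*(r(x-a)).\label{cost2}
\end{gather}
Using the parameters $a-\eps$ and $r$ in the definition of $I_N(x-2\eps)$, and then Lemma \ref{lip}, we deduce that $\limsup I_N(x)\le I(x)$. This will complete the proof of Proposition \ref{limit}.

Assume first that $a>0$, so that $A(z)>0$. Let $\theta=a/2A(z)$ and $\eta=\eps^2/(8A\theta^2)$. Choose $\pi=\sum_lp_l\delta_{s_l}$ in \eqref{defAz}, with $p_l>0$, such that $2\iint\psi(st)\,d\rho\,d\rho\ge A(z)-\eta$. The nonzero coordinates of $u$ are those of $z$ and, for each $l$,
\[
n_l=\lceil2\theta p_l\sqrt N/s_l^2\rceil\quad\text{coordinates equal to}\quad\mathrm{sgn}(s_l)\sqrt{p_l/n_l}\sim s_l\,(2\theta\sqrt N)^{-1/2}.
\]
This is a unit vector with $O(\sqrt N)$ nonzero coordinates. Fix $\theta'>0$. In \eqref{laplace}, the terms involving a coordinate of $z$ have arguments of order $N^{1/4}$ or $N^{1/2}$, to which \eqref{flat} applies. Hence
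\[
\frac1N\log\E e^{\theta'N\langle u,X_Nu\rangle}\longrightarrow\ell(\theta')=2\theta'^2\iint\psi\Big(\frac{\theta'}\theta st\Big)d\rho(s)\,d\rho(t).
\]
The set of measures $\pi$ in \eqref{defAz} is invariant under dilations, so $\ell(\theta')\le A(z)\theta'^2$ for all $\theta'>0$. On the other hand, $\ell(\theta)\ge(A(z)-\eta)\theta^2$.

Let $\tilde\Pp$ have density proportional to $e^{\theta N\langle u,X_Nu\rangle}$ with respect to $\Pp$. For $|t|<\theta$,
\[
\lim\frac1N\log\tilde\E e^{tN\langle u,X_Nu\rangle}=\ell(\theta+t)-\ell(\theta)\le at+At^2+\frac{\eps^2}{8A}.
\]
Chernoff's inequality with $t=\pm\eps/2A$ shows that $\tilde\Pp(|\langle u,X_Nu\rangle-a|\le\eps)\to1$. Undoing the tilt, we obtain
\[
\limsup D_{N,u}(a-\eps)\le\theta(a+\eps)-\ell(\theta)\le\frac{a^2}{4A(z)}+\theta\eps+\frac{\eps^2}{8A},
\]
which is \eqref{cost1}. If $a=0$, we build $u$ in the same way from $\theta=1$ and any $\pi$. Then \eqref{cost1} follows from \eqref{norm}.

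We turn to \eqref{cost2}. Put $s=r(x-a)$ and $f_N=\Lambda_{u,N^{1/20}}$. By the central limit theorem, $Y_u$ converges in law to $Y_z$. So by Fatou's lemma, whenever $\tau_N\to\tau$,
\begin{equation}\label{fatou}
\liminf f_N(\tau_N)\ge\Lambda_z(\tau)\ge\tau s-\Lambda_z^*(s).
\end{equation}
Choose $\tau_0$ with $\tau_0r\eps>\Lambda_z^*(s)$. The concave function $\tau\mapsto\tau(s-r\eps)-f_N(\tau)$ vanishes at $0$, and by \eqref{fatou} it is negative at $\tau_0$ for large $N$. Its maximum is thus attained at some $\tau_N\in[0,\tau_0]$. Applying \eqref{fatou} along convergent subsequences of $(\tau_N)$ gives \eqref{cost2}. \qed

\medskip
When $z=0$, this argument does not use \eqref{flat}. Taking $z=0$ and $a=r=x$, we see that under Assumption \ref{A1} alone
\begin{equation}\label{clique}
\limsup_{N\to\infty}I_N(x)\le\frac{x^2}{4A_*}.
\end{equation}

\subsection{Proofs of Theorem \ref{ldp} and Proposition \ref{univ}}

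\begin{proof}[Proof of Theorem \ref{ldp}]
The LDP and the comparison with $\IG$ follow from Theorem \ref{general} and Propositions \ref{bulk} and \ref{limit}. The upper bound in \eqref{growth} is \eqref{clique}.

For the lower bound, fix $\theta>0$. In \eqref{laplace}, we may replace $\psi(\sqrt{2N}\theta v_i^2)$ by $\psi(2\theta\sqrt Nv_i^2)$ with an error $o(1)$, uniformly in the unit vector $v$. Indeed, the terms with $v_i^2\le N^{-1/4}$ contribute $O(N^{-1/4})$, and in the others both values tend to $B_+/2$. The left-hand side of \eqref{laplace} is therefore at most $A_*\theta^2+o(1)$. So for fixed $t>0$, $\Pp(\langle v,X_Nv\rangle\ge t)\le e^{-Nt^2/4A_*+o(N)}$ uniformly in $v$.

By \eqref{norm}, $\Pp(\|X_N\|\ge4Ax)\le2e^{-Nx^2/4}$ for $x\ge2$. Take a $1/(8Ax^2)$-net of the sphere with at most $(24Ax^2)^N$ points. If $\lambda_{X_N}\ge x$ and $\|X_N\|\le4Ax$, then $\langle v,X_Nv\rangle\ge x-1/x$ for some point $v$ of the net. Hence
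\[
I_\mu(x)\ge\min\Big\{\frac{x^2}4,\ \frac{(x-1/x)^2}{4A_*}-\log(24Ax^2)\Big\},
\]
and \eqref{growth} follows since $A_*\ge1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{univ}]
If $A=1$, apply Proposition \ref{bulk} and Theorem \ref{general}. If $A>1$, take $m\ne0$ with $\psi(m)>1/2$, and let $\pi=p\delta_t+(1-p)\delta_{m/t}$. Letting $t\to\infty$ and using $\psi\ge0$, we find
\[
A_*\ge4p(1-p)\psi(m)+(1-p)^2,
\]
which exceeds $1$ for small $p>0$. Since $\IG(x)\sim x^2/4$, \eqref{clique} shows that $\limsup I_N(x)<\IG(x)$ for large $x$.
\end{proof}

\section{Case where $\psi$ oscillates}\label{sec:osc}

We now prove Theorem \ref{fail}. We construct a law whose tails alternate, over very long intervals, between those of two Gaussian laws. The cheapest deviation uses one entry of size $\sqrt N$, and its cost depends on which of the two tails is seen at that scale.

\subsection{Construction of the law}

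Let $t_0=1$ and $\Delta_k=[t_k,e^{5t_k}]$, where $(t_k)$ increases very fast. Put $\chi_k=0$ for even $k$ and $\chi_k=1$ for odd $k$. If the gaps between the $\Delta_k$ are long enough on the logarithmic scale, there is a smooth function $\chi:\R_+\to[0,1]$ such that
\[
\chi=0\text{ on }[0,1],\qquad\chi=\chi_k\text{ on }\Delta_k,\qquad|y\chi'(y)|+|y^2\chi''(y)|\le1/4 .
\]
The function $V(y)=(1+\chi(|y|))y^2/2$ satisfies $y^2/2\le V\le y^2$ and $V''\ge1/2$. Let
\[
\mu_0=(2\pi)^{-1/2}e^{-V(y)}dy+c\,\delta_0,
\]
where $c\in(0,1)$ is chosen to give total mass $1$. Denote by $\sigma_0^2$ the variance of $\mu_0$ and by $L_0$ its log-Laplace transform. Our law $\mu$ is the image of $\mu_0$ under $y\mapsto y/\sigma_0$.

\begin{lemma}\label{law}
The law $\mu$ is symmetric, $1<A=A_*<\infty$, $L''$ is bounded, and $\Lambda_{e_1}(1/2A)=+\infty$. Moreover, let $N_k=\lceil e^{4t_k}\rceil$. Then \eqref{flat} holds along $(N_{2k})$ with $B_\pm=A$, and along $(N_{2k+1})$ with $B_\pm=A/2$.
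\end{lemma}

\begin{proof}
The measure $\mu_0$ is obtained from the standard Gaussian law by moving mass symmetrically to the origin. Hence $\sigma_0<1$ and $L_0(t)=\log\int\cosh(ty)\,d\mu_0(y)\le t^2/2$. From $V\le y^2$ we also get $L_0(t)\ge t^2/4-\log\sqrt2$.

Let $4t_k\le t\le e^{5t_k}/2$. In $\int e^{ty}d\mu_0(y)$, the region $y\le t_k$ contributes at most $e^{t^2/4}$, and the region $y\ge e^{5t_k}$ contributes $O(1)$. On $\Delta_k$ the integrand is Gaussian, and its peak $t/(1+\chi_k)$ lies in $\Delta_k$, at distance at least $1$ from the endpoints. Therefore
\[
L_0(t)=\frac{t^2}{2(1+\chi_k)}+O(1),
\]
uniformly in $k$ and $t$. As $\psi(t)=L_0(t/\sigma_0)/t^2$, this gives $A=\sigma_0^{-2}$ and both cases of \eqref{flat}. By symmetry and Remark \ref{simple}, $A_*=A$. Also $\Lambda_{e_1}(1/2A)=\log\int e^{y^2/2}d\mu_0(y)$ is infinite, since $\chi$ vanishes on a set of infinite Lebesgue measure.

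Finally, $L_0''(t)$ is the variance of $\mu_0$ tilted by $e^{ty}$. This tilted law is a mixture of $\delta_0$, with weight at most $\sqrt2e^{-t^2/4}$, and of the law with density proportional to $e^{ty-V(y)}$. Since $V''\ge1/2$, the latter has variance at most $2$ by the Brascamp--Lieb inequality \cite{BL}. Integrating in $t$, its mean is at most $2|t|$ in absolute value. Thus $L_0''(t)\le2+4\sqrt2\,t^2e^{-t^2/4}$.
\end{proof}

\subsection{Proof of Theorem \ref{fail}}

By Proposition \ref{limit}, $I_N$ converges along $(N_{2k})$ and $(N_{2k+1})$ to functions $I^{\rm even}$ and $I^{\rm odd}$, both of the form \eqref{defI}. By \eqref{AzB}, $A(z)=A$ in the even case, whereas in the odd case
\[
A(z)=\frac A2\big(1+(1-|z|^2)^2\big)\le A-\frac A2|z|^2 .
\]
In view of Theorem \ref{general}, it suffices to show that
\begin{equation}\label{gap}
\lim_{x\to\infty}\Big(I^{\rm even}(x)-\frac{x^2}{4A}\Big)=-\infty,\qquad\liminf_{x\to\infty}\Big(I^{\rm odd}(x)-\frac{x^2}{4A}\Big)>-\infty .
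\end{equation}

For the first claim, fix $s\in\R$, and take $z=e_1$, $r=1/g$ and $a=x-sg$ in \eqref{primal}. Since $xg(x)\to1$, we get
\[
I^{\rm even}(x)\le\frac{(x-sg)^2}{4A}+\Lambda^*_{e_1}(s)=\frac{x^2}{4A}-\Big(\frac s{2A}-\Lambda^*_{e_1}(s)\Big)+o(1).
\]
The function $\Lambda_{e_1}$ is convex and lower semicontinuous, so the supremum of the bracket over $s$ is $\Lambda_{e_1}(1/2A)=+\infty$.

For the second claim, we bound from below the expression minimized in \eqref{defI}. If $r\le g$, it is at least $\IG(x)$, which exceeds $x^2/4A$ for large $x$. It is nondecreasing in $r$ on $[1/g,\infty)$. We may thus assume that $g\le r\le1/g$. Put $d=x-r$ and $p=|z|^2$. By \eqref{defR},
\[
R(x,r)\ge\frac12\int_r^x\Big(x-s-\frac1s\Big)ds=\frac{d^2}4-\frac12\log\frac xr .
\]
Choose $\theta=\frac r{2A}(1-\frac1x)$. Then $0\le x-2A\theta\le d+1$, and so $\theta x-A\theta^2\ge(x^2-(d+1)^2)/4A$. Moreover,
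\[
1-\frac{2\sigma_z^2\theta}r\ge\max\Big\{\frac1x,\ \Big(1-\frac1A\Big)(1-p)\Big\}.
\]
By \eqref{Lam}, the expression in \eqref{defI} is therefore at least
\[
\frac{x^2}{4A}+\Big(\frac{d^2}4-\frac{(d+1)^2}{4A}\Big)+\frac{Ap\theta^2}2-\frac12\log\frac xr+\frac12\log\max\Big\{\frac1x,\ \Big(1-\frac1A\Big)(1-p)\Big\}.
\]
Since $A>1$, the first bracket is at least $cd^2-C$ for some constants $c,C>0$. Since $r\ge1/x$, the two logarithmic terms add up to at least $-\frac32\log x$. If $r\le x/2$, they are dominated by $cd^2\ge cx^2/4$. If $r>x/2$ and $p\ge1/2$, they are dominated by $Ap\theta^2/2$, which is of order $x^2$. If $r>x/2$ and $p<1/2$, they are bounded below by a constant. This proves \eqref{gap}, and hence Theorem \ref{fail}. \qed

\section{Appendix}

\subsection{The lower tail}

The following estimate is a standard consequence of truncation and of the concentration argument of \cite{GZ}; see also the appendix of \cite{CDG}. We include a proof for completeness.

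\begin{lemma}\label{lowertail}
Under Assumption \ref{A1}, for every $\delta>0$ there is $c>0$ such that $\Pp(\lambda_{X_N}\le2-\delta)\le e^{-cN^2}$ for large $N$.
\end{lemma}

\begin{proof}
Let $f(y)=(y-2+\delta)_+$ and $\Phi(H)=\frac1N\mathrm{Tr}f(H)$. By Klein's lemma and the Hoffman--Wielandt inequality \cite[Lemmas 4.4.12 and 2.1.19]{AGZ}, $\Phi$ is convex and $N^{-1/2}$-Lipschitz for the Hilbert--Schmidt norm. By Wigner's theorem, there is $\kappa>0$ such that $\Pp(\Phi(X_N)\ge4\kappa)\to1$. Let $\tilde X_N$ be built from the variables $\xi_{ij}\one_{|\xi_{ij}|\le K}$. Then
\[
|\Phi(X_N)-\Phi(\tilde X_N)|^2\le\frac2{N^2}\sum_{i\le j}\xi_{ij}^2\one_{|\xi_{ij}|>K}.
\]
By \eqref{Lam}, $\E\exp(\xi_1^2\one_{|\xi_1|>K}/4A)\to1$ as $K\to\infty$. So for $K$ large, Chernoff's inequality shows that $|\Phi(X_N)-\Phi(\tilde X_N)|\le\kappa$ outside an event of probability $e^{-cN^2}$. In particular, any median of $\Phi(\tilde X_N)$ is at least $3\kappa$ for large $N$.

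Talagrand's inequality \cite[Corollary 4.10]{Led} states that a convex $1$-Lipschitz function of independent variables with values in $[-K,K]$ deviates from its median by at least $t$ with probability at most $4e^{-t^2/16K^2}$. Now $\Phi(\tilde X_N)$ is a convex $(\sqrt2/N)$-Lipschitz function of such variables, so $\Pp(\Phi(\tilde X_N)\le\kappa)\le4e^{-c'N^2}$. Since $\lambda_{X_N}\le2-\delta$ implies $\Phi(X_N)=0$, the lemma follows.
\end{proof}

\end{document}
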